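\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=90pt]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,hyperref}
\addtocontents{toc}{\setcounter{tocdepth}{1}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\gldr}{\mathrm{GL}(d,\R)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoremain}{Theorem}
\renewcommand{\thetheoremain}{\Alph{theoremain}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

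\begin{document}

\title[Typical Lyapunov spectra]{Typical Lyapunov Spectra:\\ Periodic corners and their stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the set of Lyapunov vectors of a H\"older $\gldr$ cocycle over a two-sided shift of finite type. For a generic cocycle, the curvature of the symmetrized convex hull of this set is carried by countably many corners, each coming from a single periodic orbit. This confirms, in a precise form, the fish-like boundary conjectured by Bochi. We also show that the Lyapunov dimension is typically maximized by a periodic orbit. The results hold in every dimension and require neither domination nor fiber bunching.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A chaotic system has many invariant measures. Ergodic optimization asks which of them give extreme values to a given observable, and what the set of all values looks like. In this paper the observable is the vector of Lyapunov exponents of a linear cocycle.

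Let $T:\Sigma\to\Sigma$ be a two-sided shift of finite type. Fix $\alpha>0$ and $d\geq2$, and let $\cC$ be the space of $\alpha$-H\"older maps $A:\Sigma\to\gldr$ with the $\alpha$-H\"older topology. Put $A^n(x)=A(T^{n-1}x)\cdots A(x)$. The \emph{Lyapunov vector} $\lambda(A,\mu)\in\R^d$ of an invariant probability measure $\mu$ has coordinates
\[
\lambda_i(A,\mu)=\lim_{n\to\infty}\frac1n\int\log\sigma_i(A^n(x))\,d\mu(x),
\]
where $\sigma_1\geq\dots\geq\sigma_d$ are the singular values. The set of these vectors is the \emph{Lyapunov spectrum} of $A$. We identify a periodic orbit $\cO$ with its invariant measure.

The commutative model for the Lyapunov spectrum is the set of averages of a vector-valued function. For $e^{2\pi ix}$ over the doubling map, this set is the \emph{fish} of Bousch \cite{Bousch-fish}. Its curvature is carried by countably many corners, which come from periodic orbits. In his ICM address, Bochi \cite{Bochi-ICM} proposed a conjectural description of the Lyapunov spectra of typical regular cocycles over hyperbolic systems. One of its predictions is a boundary like that of the fish.

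We make this precise as follows. Let $\Theta(A)\subset\{1,\dots,d-1\}$ be the set of indices at which $A$ has a dominated splitting. For a set $\Theta$ of indices, let $W_\Theta$ be the group of coordinate permutations generated by the transpositions $(i,i+1)$ with $i\notin\Theta$. Define
\[
\mathcal K(A):=\overline{\operatorname{conv}}\,\{w\lambda(A,\mu):\ w\in W_{\Theta(A)},\ \mu\text{ invariant}\}.
\]
The symmetrization removes the part of the boundary that only reflects the ordering of the exponents. A \emph{corner} of $\mathcal K(A)$ is a point whose normal cone has non-empty interior.

\begin{question}\label{q:fish}
For a typical $A\in\cC$, is the curvature of $\mathcal K(A)$ carried by corners which come from periodic orbits?
\end{question}

For Birkhoff averages, Contreras \cite{Contreras} proved that a generic Lipschitz function over an expanding map is maximized by a periodic orbit. This was extended to hyperbolic systems in \cite{HLMXZ}, and probabilistic versions appear in \cite{BZ,GSZ,HKL}. Less is known for cocycles. Bochi and Rams \cite{BR} proved that optimizing measures have zero entropy for certain dominated $2\times2$ cocycles. Bochi and Garibaldi \cite{BG} constructed extremal norms under bunching and irreducibility assumptions. Breuillard and Sert \cite{BS} studied the analogous convex body for a set of matrices and showed that it need not be a polytope. Maximizing measures can be aperiodic even for a pair of matrices \cite{BM}.

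Our first result answers Question \ref{q:fish}.

\begin{theoremain}\label{thm:A}
For every $A$ in a residual subset of $\cC$, there is an open set of full measure of unit vectors $c\in\R^d$ with the following property. The maximum of $\ip c\cdot$ on $\mathcal K(A)$ is attained at a single point. This point is a corner of the form $w\lambda(A,\cO)$, where $\cO$ is a periodic orbit, and no other invariant measure has Lyapunov vector $\lambda(A,\cO)$.
\end{theoremain}

Thus the integral Gauss curvature of $\mathcal K(A)$ is purely atomic, and $\mathcal K(A)$ is the closed convex hull of its periodic corners.

One can also prescribe the direction. Let
\[
\cC_\Theta:=\{A\in\cC:\Theta\subset\Theta(A)\},\qquad
\fa_\Theta:=\{c\in\R^d: c_i\geq c_{i+1}\text{ for all } i\notin\Theta\}.
\]
The set $\cC_\Theta$ is open, and $\cC_\emptyset=\cC$. For $(A,c)\in\cC_\Theta\times\fa_\Theta$, a measure is \emph{maximizing} if it maximizes $\ip c{\lambda(A,\cdot)}$. We call $(A,c)$ \emph{locked} if one periodic orbit is the unique maximizing measure for all pairs in a neighborhood of $(A,c)$ in $\cC_\Theta\times\fa_\Theta$.

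\begin{theoremain}\label{thm:B}
For every $\Theta$ and every $c\in\fa_\Theta$ with $c_1+\dots+c_d\neq0$, the set of $A$ for which $(A,c)$ is locked is open and dense in $\cC_\Theta$.
\end{theoremain}

In fact, a small random perturbation of any cocycle is almost surely locked (Theorem \ref{thm:random}). The case $\Theta=\emptyset$ includes all the weights
\[
c(s)=(1,\dots,1,s-\lfloor s\rfloor,0,\dots,0),\qquad 0<s\leq d,
\]
with $\lfloor s\rfloor$ ones. They define the \emph{Lyapunov dimension} $\max\{s\in[0,d]:\ip{c(s)}{\lambda(A,\mu)}\geq0\}$ of $\mu$. Eden \cite{Eden} asked whether the largest Lyapunov dimension on an attractor is attained at an equilibrium or a periodic orbit. We obtain the analogue for typical cocycles. Let $\mathcal V\subset\cC$ be the open set of cocycles which have $\lambda_1+\dots+\lambda_d<0$ for all measures and $\lambda_1>0$ for some periodic orbit.

\begin{theoremain}\label{thm:C}
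For an open and dense set of $A\in\mathcal V$, the Lyapunov dimension is maximized by a unique invariant measure, and this measure is periodic.
\end{theoremain}

We do not address the other parts of Bochi's description; see Section \ref{sec:questions}.

\subsection{Ideas of the proofs and organization}
In general $\ip c{\lambda(A,\mu)}$ is not the integral of a continuous function. Even when it is, that function may be less regular than the allowed perturbations. So the argument of \cite{Contreras} does not apply. We use random perturbations of two kinds, defined in Section \ref{sec:pre}.

Scalar perturbations make the maximizing measure stable to second order. In Section \ref{sec:freq} we deduce that its word frequencies are rational, with denominators of linear size at infinitely many scales. In Section \ref{sec:support} we show that, if the measure is not periodic, then its Oseledets splitting is dominated on its support. The support also contains long words whose pasts and futures can be matched in two ways. Both matchings are optimal, so their actions nearly agree. In Section \ref{sec:ties} we use matrix perturbations near the two ends of the word to show that such ties are exponentially unlikely. Section \ref{sec:lock} gives a criterion for locking, and Section \ref{sec:proofs} proves the main theorems.

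Several ingredients have precedents. Random series of cylinder functions were used in \cite{BZ}; for the use of convexity in the parameter, compare \cite{GSZ}. The lower bound on frequencies is Boshernitzan's condition \cite{Bosh}, which Damanik and Lenz \cite{DL} related to uniformity of cocycles. The analysis of bispecial words follows Cassaigne \cite{Cas}. Locking for Birkhoff averages goes back to \cite{YH}.

\section{Preliminaries}\label{sec:pre}

\subsection{Symbolic dynamics}
We have $\Sigma\subset\cA^\Z$ with $\cA$ finite, and we may assume that $\Sigma$ is a one-step Markov shift. The distance between $x\neq y$ is $e^{-n}$, where $n=\min\{|i|:x_i\neq y_i\}$. We write $x[i,j]$ and $x[i,j)$ for subwords. For a word $u$, put $[u]=\{x:x[0,|u|)=u\}$, and let $1_u$ be its indicator. Birkhoff sums are denoted by $S_n$, and the spectral radius by $\rad$. A word of a subshift is \emph{right (left) special} if it has at least two one-letter extensions to the right (left), and \emph{bispecial} if it is both.

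\subsection{Dominated splitting}
By \cite{BGo}, a continuous cocycle has a dominated splitting of index $i$ over a compact invariant set if and only if $\sigma_{i+1}(A^n)/\sigma_i(A^n)$ decays exponentially, uniformly on that set. In this case $\lambda_1+\dots+\lambda_i$ is continuous in the measure, and
\begin{equation}\label{eq:mult}
\|\wedge^iA^{n+n'}(x)\|\geq C^{-1}\|\wedge^iA^{n'}(T^nx)\|\,\|\wedge^iA^n(x)\|,
\end{equation}
with $C$ locally uniform in $A$. The same is true for $i=d$. For the other $i$, the sum $\lambda_1+\dots+\lambda_i$ is upper semicontinuous in the measure. Setting $c_{d+1}=0$, we have
\[
\ip c\lambda=\sum_{i=1}^d(c_i-c_{i+1})(\lambda_1+\dots+\lambda_i).
\]
Hence every pair in $\cC_\Theta\times\fa_\Theta$ has an ergodic maximizing measure.

\subsection{Three known results}
We shall use the following facts.
\begin{itemize}
\item[(F1)] \cite[Appendix A]{Morris} Let $(f_n)$ be a subadditive sequence of upper semicontinuous functions with values in $[-\infty,\infty)$, over a continuous map of a compact metric space. Then $\lim\frac1n\sup f_n$ is the maximum of $\lim\frac1n\int f_n\,d\nu$ over ergodic $\nu$.
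\item[(F2)] \cite{Bousch-W} Let $\phi$ be a H\"older function on a transitive shift of finite type, with maximal average $\beta$. Then $\phi=\beta-\psi+h\circ T-h$ with $h,\psi$ continuous and $\psi\geq0$.
\item[(F3)] \cite{OW} If $\mu$ is ergodic with entropy $h$, then for almost every $x$ the first return time of $x$ to $[x[0,n)]$ is $e^{hn+o(n)}$.
\end{itemize}

\subsection{Chains}
Let $\Omega$ be a two-sided Markov shift on a finite or countable alphabet, and let $\Lambda\subset\Omega$. An \emph{$N$-chain in $\Lambda$} is a sequence $(x^i,n_i)_{i\in\Z}$, with $n_i\geq1$ and $x^i,T^{n_i}x^i\in\Lambda$, such that $T^{n_i}x^i$ and $x^{i+1}$ agree on $[-N,N]$. Its \emph{concatenation} is the point formed by the words $x^i[0,n_i)$, the word with $i=1$ starting at position $0$. The next lemma, a quantitative form of Kalinin's closing argument \cite{Kalinin}, is proved in the Appendix.

\begin{lemma}\label{lem:closing}
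Let $\nu$ be ergodic on $\Omega$. Let $B$ be a bounded matrix-valued map with $\|B(x)-B(y)\|\leq Ce^{-\alpha n}$ whenever $x,y$ agree on $[-n,n]$. Assume that its top exponent is finite and simple, with Oseledets line $E(x)$, and put $g(x)=\log\|B(x)|_{E(x)}\|$. Then there are sets $\Lambda$ of measure arbitrarily close to $1$, and constants $C,\theta>0$ depending on $\Lambda$, with the following property. Let $z$ be the concatenation of an $N$-chain in $\Lambda$, with $N$ large. Put $n=n_1+\dots+n_k$ and $S=\sum_{i=1}^kS_{n_i}g(x^i)$. Then
\begin{itemize}
\item[(i)] $\log\|B^n(z)\|\geq S-ke^{-\theta N}-C$;
\item[(ii)] if the chain has period $k$, then $|\log\rad B^n(z)-S|\leq ke^{-\theta N}$.
\end{itemize}
\end{lemma}

\subsection{Random perturbations}\label{subsec:random}
Fix $A\in\cC_\Theta$ and a small $\epsilon_0>0$. Put $\tau_n=\epsilon_0n^{-2}e^{-\alpha n}$ and
\begin{equation}\label{eq:random}
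A_\omega(x)=\exp\Big(\sum_{n\geq1}\tau_ns_{x[-n,n]}\Big)\Big(A(x)+\sum_{n\geq1}\tau_n\big(\xi_{x[-n,0]}+\zeta_{x[0,n]}\big)\Big).
\end{equation}
Here $\omega$ consists of independent variables indexed by words. Each $s_u$ is uniform in $[-1,1]$, and each $\xi_u,\zeta_u$ is uniform in the unit ball of $d\times d$ matrices. The H\"older distance from $A_\omega$ to $A$ is $O(\epsilon_0)$, so $A_\omega\in\cC_\Theta$.

Until Section \ref{sec:proofs}, we fix $c\in\fa_\Theta$ with $\sigma:=\sum c_i\neq0$. For $B\in\cC_\Theta$ and a word $u$, put
\[
b_u(t)=\max_\nu\big(\ip c{\lambda(B,\nu)}+t\nu[u]\big),\qquad\beta=b_u(0).
\]
A maximizing measure $\mu$ of $(B,c)$ is \emph{stable} if, for some $C$,
\begin{equation}\label{eq:stable}
b_u(t)\leq\beta+t\mu[u]+e^{C|u|}t^2\qquad\text{for all words $u$ and all $t\in\R$.}
\end{equation}
A stable measure is the only maximizing measure, and so it is ergodic.

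\begin{lemma}\label{lem:stable}
Almost surely, $(A_\omega,c)$ has a stable maximizing measure.
\end{lemma}

\begin{proof}
Let $|u|=2n+1\geq3$ and fix all variables except $s_u$. Then $b_u(t)=b(t_0+t)$, where $t_0=\sigma\tau_ns_u$ and $b$ is a fixed convex function with slopes in $[0,1]$. The measure $b''$ has mass at most $1$. By the Hardy--Littlewood inequality, its maximal function at $t_0$ exceeds $K$ with probability at most $C/(K\tau_n)$. Otherwise $b$ is differentiable at $t_0$, and $b(t_0+t)\leq b(t_0)+tb'(t_0)+Kt^2$. Moreover $b'(t_0)=\mu[u]$ for every maximizing $\mu$. Take $K=e^{C'n}$ with $C'$ large and apply the Borel--Cantelli lemma. The maximal function is almost surely finite for the finitely many exceptional words. Finally, every cylinder is a disjoint union of at most $|\cA|^2$ cylinders of the kind just treated, and convexity gives \eqref{eq:stable} for it.
\end{proof}

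\section{Word frequencies of a stable measure}\label{sec:freq}

In this section and the next, $\mu$ is a stable maximizing measure of a pair $(A,c)$, and $\mu$ is \emph{not periodic}. We put $X=\supp\mu$ and $\lambda_i=\lambda_i(A,\mu)$.

Let $R=\{r:\lambda_r>\lambda_{r+1}\}$ be the \emph{gap set}. It contains $\Theta$ and cuts $\{1,\dots,d\}$ into blocks. Let $\bar c$ be obtained by averaging $c$ on each block, and put $\bar a_r=\bar c_r-\bar c_{r+1}$, with $\bar c_{d+1}=0$. Since $c$ is non-increasing on each block, Chebyshev's sum inequality gives
\begin{equation}\label{eq:average}
\ip{\bar c}{\lambda(A,\nu)}\leq\ip c{\lambda(A,\nu)}\quad\text{for all $\nu$, with equality for $\nu=\mu$.}
\end{equation}
Apply Lemma \ref{lem:closing} to $\wedge^rA$ for $r\in R\cup\{d\}$. We get bounded functions $g_r$, a common set $\Lambda$ with $\mu(\Lambda)>0.95$, and an exponent $\theta_0>0$. The function $g=\sum\bar a_rg_r$ has integral $\beta$. Write $v_N(x)=x[-N,N]$.

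\subsection{Approximate coboundaries}

\begin{lemma}\label{lem:cob}
There are $\theta>0$ and an integer $m\geq2$ such that the following holds for large $N$. There are a set $G_N\subset\Lambda$ with $\mu(\Lambda\setminus G_N)\leq e^{-\theta N}$, and functions $H_u$ of $v_N$, such that
\begin{equation}\label{eq:cob}
\big|S_n1_u(x)-n\mu[u]-H_u(T^nx)+H_u(x)\big|\leq e^{-\theta N}
\end{equation}
whenever $|u|\leq N/m$, $x\in G_N$, $T^nx\in\Lambda$ and $0\leq n\leq e^{\theta N}$.
\end{lemma}

\begin{proof}
Let $\hat T$ be the first return map to $\Lambda$, and let $\hat S$ denote the Birkhoff sum up to the first return. Fix $u$ with $|u|\leq N$. Put
\[
f_t=\hat S\big(g+t1_u-b_u(t)\big)-C_0e^{-\theta_0N},\qquad C_0=\sum|\bar a_r|.
\]
Regard $x\in\Lambda$ as an edge of weight $f_t(x)$ from $v_N(x)$ to $v_N(\hat Tx)$. After we discard an invariant null set, this graph is strongly connected, by ergodicity. It has finitely many vertices. A closed path gives a periodic $N$-chain. By Lemma \ref{lem:closing}(ii), \eqref{eq:average} and the definition of $b_u$, its weight is at most $0$. Hence the supremum $h_t(v)$ of the weights of paths from a fixed vertex to $v$ is finite. Viewing $h_t$ as a function on $\Lambda$, we have
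\[
e_t:=h_t\circ\hat T-h_t-f_t\geq0,\qquad \int_\Lambda e_t\,d\mu\leq e^{C|u|}t^2+C_0e^{-\theta_0N},
\]
by Kac's formula and \eqref{eq:stable}. Take $t=e^{-\theta_0N/2}$ and $H_u=(h_t-h_0)/t$. Then
\[
\frac{e_0-e_t}t=\hat S\Big(1_u-\frac{b_u(t)-\beta}t\Big)-H_u\circ\hat T+H_u .
\]
Also $0\leq(b_u(t)-\beta)/t-\mu[u]\leq e^{C|u|}t$. So the function $E_u=|\hat S(1_u-\mu[u])-H_u\circ\hat T+H_u|$ has integral $O(e^{C|u|-\theta_0N/2})$ over $\Lambda$.

Let $E=\sum_{|u|\leq N/m}E_u$, extended by zero outside $\Lambda$. For $m$ large and $\theta=\theta_0/10$, we have $\int E\,d\mu\leq e^{-3\theta N}$. By Markov's inequality we may take $G_N=\{x\in\Lambda:S_{\lfloor e^{\theta N}\rfloor}E(x)\leq e^{-\theta N}\}$.
\end{proof}

Fix an integer $M$. Let $D_k$ be the set of $x$ such that some word of length $k-1$ occurs twice in $x[0,(M+1)k)$.

\begin{lemma}\label{lem:ends}
Let $k$ be large, $N=mk$ and $n=Mk$. On the set $(G_N\cap T^{-n}\Lambda)\setminus D_k$, the word $x[0,n)$ is determined by $v_N(x)$ and $v_N(T^nx)$.
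\end{lemma}

\begin{proof}
Let $x,y$ in this set have the same two end words. By \eqref{eq:cob}, the integers $S_n1_u(x)$ and $S_n1_u(y)$ are equal whenever $|u|=k$. Suppose that $x$ and $y$ agree on $[0,j+k-1)$, with $j<n$. The word $y[j,j+k)$ occurs in $x$ at some position in $[0,n)$. This position is $j$, because $x\notin D_k$. The lemma follows by induction on $j$.
\end{proof}

\subsection{Denominators}

\begin{lemma}\label{lem:rational}
All the numbers $\mu[u]$ are rational. The least common denominator $q(k)$ of those with $|u|\leq k$ satisfies $k<q(k)\leq e^{o(k)}$.
\end{lemma}

\begin{proof}
We first show that the entropy $h$ of $\mu$ is zero. Suppose that $h>0$. By (F3), the set of points whose initial word of length $\lfloor k/2\rfloor$ recurs within $(M+1)k$ steps has measure tending to $0$. A point of $D_k$ visits this set at least $k/4$ times in $(M+1)k$ steps, so $\mu(D_k)\to0$. By Lemma \ref{lem:ends}, a set of measure at least $1/2$ is covered by $|\cA|^{4mk+2}$ cylinders of length $Mk$. The Shannon--McMillan--Breiman theorem gives $Mh\leq4m\log|\cA|$. This is false for large $M$.

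Since $h=0$, the map $v_N$ is constant on a subset of $G_N$ of measure $e^{-o(N)}$. Some point of this subset returns to it at a time $n_N=e^{o(N)}$. By \eqref{eq:cob}, if $|u|\leq N/m$, then $\mu[u]$ is within $e^{-\theta N}$ of a fraction with denominator $n_N$. For all large $N$ we have $2e^{-\theta N}<1/(n_Nn_{N+1})$. So these fractions do not change as $N$ increases, and they equal $\mu[u]$. Thus $q(\lfloor N/m\rfloor)\leq n_N$. Finally, $X$ has at most $q(k)$ words of length $k$, and it has at least $k+1$ because it is infinite.
\end{proof}

In particular $X$ has zero topological entropy. Also, for large $N$ and any integer $n$,
\begin{equation}\label{eq:divides}
\operatorname{dist}(n\mu[u],\Z)\leq3e^{-\theta N}\text{ for all }|u|\leq N/m
\quad\Longrightarrow\quad q(\lfloor N/m\rfloor)\mid n .
\end{equation}

Fix $M$, a number $0<\epsilon<1/1000$, and a finite list of bounded functions which includes $1_\Lambda$. We call $x$ \emph{$k$-typical} if two conditions hold:
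\begin{itemize}
\item on every subinterval of $[0,(M+1)k)$ of length at least $\epsilon k$, the Birkhoff averages of the listed functions along $x$ are $\epsilon$-close to their integrals;
\item $T^jx\notin\Lambda\setminus G_N$ for all $0\leq j<(M+1)k$ and $N\geq\epsilon k$.
\end{itemize}
By Birkhoff's theorem and Lemma \ref{lem:cob}, the measure of the set of $k$-typical points tends to $1$.

\begin{lemma}\label{lem:repeat}
Let $x$ be $k$-typical, with $k$ large. Two occurrences in $x[0,(M+1)k)$ of a word of length $l\geq5\epsilon k$ are at distance at least $q(\lfloor l/5m\rfloor)$.
\end{lemma}

\begin{proof}
Let $i<j$ be their positions, and let $N=\lfloor l/4\rfloor$. Visits to $\Lambda$ have density above $1/2$, so there is $s\in[l/3,2l/3]$ with $T^{i+s}x,T^{j+s}x\in G_N$. These points have the same $v_N$. Apply \eqref{eq:cob} and \eqref{eq:divides} with $n=j-i$.
\end{proof}

\begin{proposition}\label{prop:linear}
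We have $\liminf_{k\to\infty}q(k)/k<\infty$.
\end{proposition}

\begin{proof}
Suppose that $q(k)/k\to\infty$. By Lemma \ref{lem:repeat}, $\mu(D_k)\to0$ for every $M$. Put $N=mk$, $n=Mk$ and $N'=\lfloor n/3\rfloor$. Call a word $v$ of $X$ of length $2N+1$ \emph{heavy} if $G_N$ contains at least a tenth of the mass of $\{v_N=v\}$. For large $k$, the set
\[
Z=\{x\in G_N\setminus D_k:\ T^nx\in G_N,\ v_N(T^nx)\text{ is heavy},\ T^{N'}x\in G_{N'}\}\cap X
\]
has measure at least $1/2$. We count the words $x[0,n)$ with $x\in Z$ in two ways.

By \eqref{eq:cob} and \eqref{eq:divides}, return times to a set $G_{N'}\cap\{v_{N'}=v\}$ are at least $q(\lfloor N'/m\rfloor)$. Its measure is at most the inverse of this number. So there are at least $q(\lfloor N'/m\rfloor)/2$ words.

On the other hand, $v_N(x)$ takes at most $q(2N+1)$ values. Fix one, and let $\mathcal F$ be the set of corresponding values of $v_N(T^nx)$. By \eqref{eq:cob}, the values of each $H_u$ on $\mathcal F$ agree modulo $1$ up to $2e^{-\theta N}$. By \eqref{eq:cob} and \eqref{eq:divides}, return times to $G_N\cap\{v_N\in\mathcal F\}$ are at least $q(k)$. This set therefore has measure at most $1/q(k)$. Each word of $\mathcal F$ contributes at least $1/(10q(2N+1))$ to it. Lemma \ref{lem:ends} now gives
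\[
q(\lfloor Mk/3m\rfloor)\leq20\,q(3mk)^2/q(k).
\]
Put $Q_i=\log q((3m)^i)$ and $\delta_i=Q_{i+1}-Q_i\geq0$. Take $k=(3m)^i$ and $M=(3m)^{j+1}$. For each $j\geq3$ and all large $i$ we get
\[
\delta_{i+1}+\dots+\delta_{i+j-1}\leq\delta_i+\log20 .
\]
Summing over $i<I$ gives $(j-2)Q_I\leq I\log20+O_j(1)$. For large $j$ this contradicts $Q_I\geq I\log(3m)$.
\end{proof}

\section{The support of an aperiodic stable measure}\label{sec:support}

By Proposition \ref{prop:linear}, there is $C_1\geq1$ such that $q(k)\leq C_1k$ for infinitely many $k$. We call these $k$ \emph{good}. If $k$ is good, every word of $X$ of length at most $k$ has measure at least $1/(C_1k)$. We use typical points with $M=1$.

\subsection{All words are typical}

\begin{lemma}\label{lem:typical}
For every large good $k$ the following hold.
\begin{itemize}
\item[(i)] Every word of $X$ of length at most $k/2$ occurs in $x[0,k)$ for some $k$-typical $x$.
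\item[(ii)] Every period of a word of $X$ of length $l\in[10\epsilon k,k/2]$ exceeds $l/10m$.
\item[(iii)] Let $z$ be a sequence whose words of length $\lfloor k/10\rfloor$ all belong to $X$, and let $N=\lfloor k/100\rfloor$. Then a shift of $z$ is the concatenation of an $N$-chain in $G_N$. Its segments have lengths in $[k/100,k/10]$, and on each of them the averages of the listed functions are $\epsilon$-close to their integrals. If $T^pz=z$ with $p\geq k$, the chain can be chosen periodic, of total length $p$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $u$ be the word and $l=\lfloor k/4\rfloor$. It suffices to show that $\bigcup_{j=0}^lT^{-j}[u]$ has measure at least $1/(4C_1)$. If every occurrence of $u$ in $X$ is followed by another within $l$ steps, the union has full measure. Otherwise some word $v$ of $X$, of length $|u|+l$, contains $u$ only as a prefix. The sets $T^{-j}[v]$, $0\leq j\leq l$, are then disjoint, and the bound follows.

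(ii) If $p\leq l/2$ is a period, the prefix of length $\lceil l/2\rceil$ recurs at distance $p$. Use (i), Lemma \ref{lem:repeat} and $q(j)\geq j+1$.

(iii) Cover $z$ by windows of length $\lfloor k/10\rfloor$, with successive starting points at distances in $[k/25,k/20]$. Realize each window in a typical point, by (i). In the overlap of two successive windows, take the central interval of length $N$. It contains a time at which both typical points are in $\Lambda$, hence in $G_N$. Switch from one point to the other at that time. If $T^pz=z$, all choices can be made periodically.
\end{proof}

Let $\mathcal D$ be the compact set of matrices $\operatorname{diag}(e^{\lambda_1},\dots,e^{\lambda_d})\,O$, where $O$ is orthogonal and block diagonal for the blocks defined by $R$.

\begin{proposition}\label{prop:frame}
For every $\delta>0$ there is a locally constant $\Gamma:\Sigma\to\gldr$ such that $\Gamma(Tx)^{-1}A(x)\Gamma(x)$ is at distance less than $\delta$ from $\mathcal D$ for all $x\in X$.
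\end{proposition}

\begin{proof}
Lemma \ref{lem:typical}(iii), with $1_u$ in the list, shows that $\mu$ is the only invariant measure on $X$. By (F1), for every $i$ and every $\epsilon>0$,
\[
\log\|\wedge^iA^n(x)\|\leq n(\lambda_1+\dots+\lambda_i+\epsilon)+C\qquad(x\in X,\ n\geq0).
\]
For $r\in R$, put $g_r$ in the list. Lemmas \ref{lem:typical}(iii) and \ref{lem:closing}(i) give
\[
\log\|\wedge^rA^n(x)\|\geq n(\lambda_1+\dots+\lambda_r-2\epsilon)-C\qquad(x\in X,\ n\geq0).
\]
Since $\sigma_r/\sigma_{r+1}=\|\wedge^r\|^2/(\|\wedge^{r-1}\|\|\wedge^{r+1}\|)$, every index $r\in R$ is dominated over $X$. So there is a continuous invariant splitting over $X$, with one bundle for each block.

Consider the bundle with exponent $\lambda_i$. By (F1), applied to the cocycle and to its inverse, $\frac1n\log\|A^n(x)v\|\to\lambda_i$ as $n\to\pm\infty$, uniformly over its unit vectors. For $\eta>0$, the expression $\sum_{n\in\Z}e^{-2\eta|n|-2\lambda_in}\|A^n(x)v\|^2$ is thus the square of a continuous Euclidean norm. In this norm $A$ multiplies lengths by factors in $[e^{\lambda_i-\eta},e^{\lambda_i+\eta}]$. Since $X$ is totally disconnected, the bundles have continuous orthonormal frames. Take $\eta$ small and approximate these frames by locally constant ones.
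\end{proof}

\subsection{Cycles of extensions}

\begin{definition}\label{def:cycle}
Let $Y$ be a subshift. A \emph{cycle} in $Y$ of \emph{type} $(\vartheta,L,\varepsilon,\ell)$ and \emph{size} $N$ consists of an integer $K\in[\varepsilon N,N/L^3]$, a word $w$ of length $2N$, and words $p_i,f_i$ of length $L^2K$, indexed by a cyclic group of order at most $\ell$, such that:
\begin{itemize}
\item[(a)] all the words $p_iwf_i$ and $p_{i+1}wf_i$ belong to $Y$;
\item[(b)] no subword of $w$ of length at least $LK/2$ has a period at most $\vartheta LK$;
\item[(c)] there are words $p,f$ of length $K$ with $\iota:=\sum_i(e_i-e_{i+1})e_i'\neq0$. Here $e_i=1$ if $p_i$ ends with $p$, $e_i'=1$ if $f_i$ begins with $f$, and these numbers are $0$ otherwise.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:cycles}
Let $\vartheta=1/(20m)$. For every integer $L\geq10$ there are a rational $\varepsilon>0$ and an integer $\ell$ such that $X$ contains cycles of type $(\vartheta,L,\varepsilon,\ell)$ and arbitrarily large size.
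\end{proposition}

\begin{proof}
Let $k$ be large and good. The word ``bounded'' means bounded independently of $k$. We use Lemma \ref{lem:typical} with $\epsilon$ as small as needed. Let $P(n)$ be the number of words of $X$ of length $n$, so $P(k)\leq C_1k$.

\medskip\noindent\textbf{Special words.}
Put $n_1=k/(200m)$. By the pigeonhole principle, $P(n_0+1)-P(n_0)$ is bounded for some $n_0\in[n_1/4,n_1/2]$. So the number of left or right special words of length $n_0$ is bounded. Call them \emph{markers}. By Lemma \ref{lem:typical}(ii), markers occur at a bounded number of positions in any word of length at most $k/2$. An extension can branch only at a marker. Hence each word of length at least $n_0$ has a bounded number of left or right extensions of any given length up to $k/2$.

A bispecial word with length in $[n_0,k/2]$ begins and ends with markers. So the number of these words is bounded too. Therefore there are $\eta>0$, independent of $k$, and $n\in[k/8,k/4]$ such that no bispecial word has length in $[n-\eta k-2,n]$.

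\medskip\noindent\textbf{A signed weight.}
Consider the real functions $z$ on the words of $X$ of length at most $n$ with
\[
z(u)=\sum_{a\in\cA}z(ua)=\sum_{a\in\cA}z(au)\qquad(|u|<n),
\]
where $z=0$ on words outside $X$. These are the circulations on the graph whose vertices and edges are the words of length $n-1$ and $n$. The graph is strongly connected. So the circulations form a space of dimension $P(n)-P(n-1)+1\geq2$, spanned by the simple directed closed paths.

Each such path, repeated to reach a length in $[k,2C_1k]$, is a periodic sequence as in Lemma \ref{lem:typical}(iii). Sum \eqref{eq:cob} along its chain. The frequency of each word $u$ with $|u|\leq n_1$ is exponentially close to $\mu[u]$. Both numbers have denominators $O(k)$, so they are equal. Thus every circulation is proportional to $\mu$ on the words of length at most $n_1$.

Choose a circulation $z\neq0$ which vanishes on these words. Let $u$ be a shortest word with $z(u)\neq0$, and write $u=au'b$ with $a,b\in\cA$. Since $z(au')=z(u'b)=0$, the word $u'$ is bispecial. Hence $n_1<|u|\leq n-\eta k$.

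\medskip\noindent\textbf{Localization.}
The distances from the markers in $u$ to the two ends of $u$ form a set of bounded cardinality. Test a bounded number of scales in geometric progression. We find $K$, at least a fixed multiple of $k$, such that $[K-1,K+L^2K]$ contains none of these distances, and such that $K\leq|u|/(4L^3)$ and $2L^2K\leq\eta k$. Remove $K$ letters from the left of $u$, and $K$ or $K-1$ letters from the right, to obtain a word $w$ of even length $2N$.

Let $w^-$ be $w$ without its last $L^2K$ letters. By the choice of $K$, the only right extension of $w^-$ of length $2N$ is $w$. So, if $|p'|=L^2K$, then $z(p'w)=z(p'w^-)=0$, because $|p'w^-|<|u|$. In the same way $z(wf')=0$ if $|f'|=L^2K$. Thus the matrix $z(p'wf')$ has zero row and column sums. It is a linear combination of simple cycles, with alternating signs, in the bipartite graph of the pairs $(p',f')$ for which $p'wf'$ belongs to $X$. This graph has bounded size.

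Since $z(u)\neq0$, there are $p,f$ of length $K$ with $z(pwf)\neq0$. So one of the simple cycles satisfies (c). Condition (b) follows from Lemma \ref{lem:typical}(ii).
\end{proof}

\section{Ties are unlikely}\label{sec:ties}

\begin{theorem}[Key theorem]\label{thm:key}
Almost surely, the maximizing measure of $(A_\omega,c)$ is periodic.
\end{theorem}

\subsection{Setting}
Let $\mathcal B$ be the set of $\omega$ which have a stable maximizing measure $\mu_\omega$ that is not periodic. By Lemma \ref{lem:stable}, we must show that $\mathcal B$ is null. Fix $\omega_0\in\mathcal B$, and use the notation $X,\lambda_i,R,\bar a_r,\mathcal D,\vartheta$ for $\mu_{\omega_0}$. Put
\[
R'=\{r\in R:\bar a_r\neq0\},\qquad\gamma=\min_{r\in R'}(\lambda_r-\lambda_{r+1}),\qquad\rho=\min\{\gamma,\alpha/2\},
\]
with $\gamma=\infty$ if $R'=\emptyset$. We make the following choices, in this order.
\begin{itemize}
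\item An integer $L$ with $\vartheta L\geq3$ and $\rho L\geq8\alpha$. If $\gamma<\alpha/2$, we also require $\gamma(2+1/L)\leq\alpha$.
\item The numbers $\varepsilon,\ell$ of Proposition \ref{prop:cycles}. We put $\delta'=\rho\varepsilon/10$ and $\kappa=e^{-\rho+\delta'}$.
\item A number $\delta>0$, small in terms of $\delta'$ and the $\lambda_i$, and the map $\Gamma$ of Proposition \ref{prop:frame}.
\item A transitive shift of finite type $Y$ with $X\subset Y\subset\Sigma$ and $h_{\rm top}(Y)<\rho\varepsilon/(10\ell)$, and a $C^0$ neighborhood $\cU$ of $A_{\omega_0}$ from a fixed countable base. We require that $\Gamma(Tx)^{-1}B(x)\Gamma(x)$ be $\delta$-close to $\mathcal D$ for all $B\in\cU$ and $x\in Y$.
\end{itemize}
For $Y$ we take the sequences whose words of some large fixed length belong to $X$.

Let $\cE$ be the set of $\omega\in\mathcal B$ such that $A_\omega\in\cU$, the gap set of $\mu_\omega$ is $R$, and $\supp\mu_\omega$ lies in $Y$ and contains arbitrarily large cycles of type $(\vartheta,L,\varepsilon,\ell)$. Then $\omega_0\in\cE$, and only countably many sets $\cE$ arise in this way. It is enough to prove that $\cE$ is null. Below, constants do not depend on $\omega$, on the cycle or on its size $N$, and $N$ is large.

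\subsection{The action of four orbits}
Let $\cN$ be the set of complex matrices within $3\delta$ of $\mathcal D$, and let $M=(M_j)\in\cN^\Z$. For $r\in R$, write $M_j$ in blocks $M_j^{ab}$ according to $d=r+(d-r)$, and consider the recursions
\begin{align*}
V_{j+1}&=(M_j^{21}+M_j^{22}V_j)(M_j^{11}+M_j^{12}V_j)^{-1},\\
U_j&=(M_j^{11}-U_{j+1}M_j^{21})^{-1}(U_{j+1}M_j^{22}-M_j^{12}).
\end{align*}
Both maps preserve the unit ball and contract it by the factor $e^{\lambda_{r+1}-\lambda_r}+O(\delta)$. So they have unique solutions $V^r_j,U^r_j$ in the unit ball. These have size $O(\delta)$ and depend holomorphically on $M$. The graphs $E^r_j$ of the $V^r_j$ form the dominant invariant flag.

Put $V=(V_0^r)_{r\in R'}$ and $U=(U^r_0)_{r\in R'}$. By contraction,
\begin{equation}\label{eq:lip}
\begin{aligned}
\|V(M)-V(M')\|&\leq C\sum_{j<0}\kappa^{|j|}\|M_j-M_j'\|,\\
\|U(M)-U(M')\|&\leq C\sum_{j\geq0}\kappa^{j}\|M_j-M_j'\|.
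\end{aligned}
\end{equation}
A direct computation gives, for each $r$,
\begin{equation}\label{eq:identity}
(I-U_{j+1}V_{j+1})(M^{11}_j+M^{12}_jV_j)=(M^{11}_j-U_{j+1}M^{21}_j)(I-U_jV_j).
\end{equation}
Define $G(U,V)=\sum_{r\in R'}\bar a_r\log\det(I-U^rV^r)$.

If $A_\omega\in\cU$ and $x\in Y$, we take $M_j(x)=\Gamma(T^{j+1}x)^{-1}A_\omega(T^jx)\Gamma(T^jx)$, and write $V(x)$ and $U(x)$. The H\"older function
\[
\phi=\bar a_d\log|\det M_0|+\sum_{r\in R'}\bar a_r\log|\det(M_0^{11}+M_0^{12}V^r_0)|
\]
satisfies $\int\phi\,d\nu=\ip{\bar c}{\lambda(A_\omega,\nu)}$ for all invariant $\nu$ on $Y$. If $x,y\in Y$ agree on $[-N,N)$, let $x*y\in Y$ be equal to $x$ on $(-\infty,N)$ and to $y$ on $[-N,\infty)$.

\begin{lemma}\label{lem:four}
Let $x_0,x_1,y_0,y_1\in Y$ agree on $[-N,N)$. Then
\[
Q:=\sum_{j\in\Z}\sum_{a,b\in\{0,1\}}(-1)^{a+b}\phi(T^j(x_a*y_b))=\sum_{a,b}(-1)^{a+b}G(U(y_b),V(x_a))+O(e^{-\alpha N}).
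\]
If the four points $x_a*y_b$ agree on an interval of length $n$ containing $[-N,N)$, then $|Q|\leq C\kappa^n$.
\end{lemma}

\begin{proof}
Replace $M_j(x_a*y_b)$ by $M_j(x_a)$ for $j<0$, and by $M_j(y_b)$ for $j\geq0$. The norms of the changes add up to $O(e^{-\alpha N})$. By \eqref{eq:lip}, $Q$ changes by $O(e^{-\alpha N})$. Now the terms with $j<0$ do not depend on $b$, so they cancel. By \eqref{eq:identity}, the term with index $j\geq0$ is $G(U_j,V_j)-G(U_{j+1},V_{j+1})$ plus a quantity independent of $a$. The sum telescopes, and the alternating sum of $G(U_j,V_j)$ tends to $0$ as $j\to+\infty$. This proves the formula.

We have $\kappa^2>e^{-\alpha}$. So \eqref{eq:lip} gives $\|V(x_0)-V(x_1)\|\leq C\kappa^N$ and $\|U(y_0)-U(y_1)\|\leq C\kappa^N$, whence $|Q|\leq C\kappa^{2N}$. For the last assertion, move the origin to the middle of the longer interval.
\end{proof}

Consider a cycle in $Y$, and place $w$ on $[-N,N)$. Choose points $x_i\in Y$ containing $p_iw$, and $y_i\in Y$ containing $wf_i$, in this position. These choices are made once, independently of $\omega$. Put
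\[
\Delta=\sum_{j\in\Z}\sum_i\big(\phi(T^j(x_i*y_i))-\phi(T^j(x_{i+1}*y_i))\big).
\]
This is a sum of at most $\ell$ expressions $Q$. Hence $\Delta=\Phi+O(e^{-\alpha N})$, where
\begin{equation}\label{eq:Phi}
\Phi=\sum_i\big(G(U(y_i),V(x_i))-G(U(y_i),V(x_{i+1}))\big).
\end{equation}

\begin{lemma}\label{lem:tie}
There is $C_2$ such that, if $\omega\in\cE$ and the cycle lies in $\supp\mu_\omega$, then
\begin{equation}\label{eq:tie}
|\Delta|\leq C_2\,\kappa^{2N+L^2K}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:four}, another choice of one of the points $x_i,y_i$ changes $\Delta$ by $O(\kappa^{2N+L^2K})$. So it suffices to find one choice with $\Delta\geq0$ and another with $\Delta\leq0$.

Since the gap set of $\mu_\omega$ is $R$, \eqref{eq:average} shows that $\mu_\omega$ maximizes the average of $\phi$ on $Y$. Take $\psi$ from (F2). It vanishes on $\supp\mu_\omega$. The two families of points in $\Delta$ have the same pasts and the same futures, so we may replace $\phi$ by $-\psi$. If $x_i=y_i\in\supp\mu_\omega$ contains $p_iwf_i$ for each $i$, then $\Delta\geq0$. If $x_{i+1}=y_i\in\supp\mu_\omega$ contains $p_{i+1}wf_i$ for each $i$, then $\Delta\leq0$.
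\end{proof}

\subsection{The probability of a tie}

\begin{proposition}\label{prop:prob}
For each cycle in $Y$ of the chosen type, the probability that $A_\omega\in\cU$ and \eqref{eq:tie} holds is at most $Ce^{-\rho K}$.
\end{proposition}

\begin{proof}
Note that $10\delta'N\leq\rho K$.

\medskip\noindent\textbf{Case 1: $\gamma\geq\alpha/2$.}
Extend $f$ by one letter so that $\iota$ remains non-zero. Let $u=pwf$, of length $2(N+K)+1$, and fix all variables except $s_u$. Scalars do not change $V$. So $\Delta$ is affine in $s_u$, and its slope is $\sigma\tau_{N+K}$ times the signed number of occurrences of $u$ in the points $x_i*y_i$ and $x_{i+1}*y_i$. Occurrences which miss $(-\infty,-N)$ or miss $[N,\infty)$ cancel. The others are displaced by at most $K+1$ from the central position. By (b), only the central position is possible. Thus the slope is $\sigma\tau_{N+K}\iota$. Since $2\rho=\alpha$, the probability is at most
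\[
C\kappa^{2N+L^2K}/\tau_{N+K}\leq CN^2\exp(\alpha K-\rho L^2K+3\delta'N)\leq Ce^{-\rho K}.
\]

\medskip\noindent\textbf{Case 2: $\gamma<\alpha/2$.}
Now $\rho=\gamma$. By the choice of $L$, \eqref{eq:tie} implies $|\Phi|\leq C\kappa^{2N+L^2K}$.

Let $u$ be the prefix of $pw$, and $u'$ the suffix of $wf$, of length $LK+1$. Put $\tau=\tau_{LK}$, $\xi=\tau\xi_u$ and $\zeta=\tau\zeta_{u'}$, and fix all the other variables. We may assume that $A_\omega\in\cU$ for some value of $(\xi,\zeta)$. Then the matrices $M_j(x)$, $x\in Y$, stay in $\cN$ for all complex $(\xi,\zeta)$ in a ball $\mathbb B$ about $0$, whose radius does not depend on $N$. We use Cauchy estimates on $\mathbb B$. Put
\[
n=N+K-LK,\qquad J=\lfloor\vartheta LK\rfloor,\qquad\text{so that}\quad 3K\leq J\leq LK-2K .
\]

\smallskip\noindent\emph{First derivatives.}
Fix a point $x_*\in Y$ with $w$ on $[-N,N)$. Put $V_i'=V(x_i)-V(x_*)$ and $U_i'=U(y_i)-U(x_*)$. At the sites $-N+LK\leq j<0$, the variable $\xi$ enters $M_j(x_i)$ if and only if it enters $M_j(x_*)$. The same holds for $\zeta$ at the sites $-N\leq j<0$. By \eqref{eq:lip}, and by symmetry,
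\begin{equation}\label{eq:sizes}
\begin{gathered}
V_i',\,U_i'=O(\kappa^{N-LK})\ \text{ on }\mathbb B,\\
V_i'=O(\kappa^N)\ \text{ if }\xi=0,\qquad U_i'=O(\kappa^N)\ \text{ if }\zeta=0 .
\end{gathered}
\end{equation}
The variable $\xi$ enters $M_{-n}(x_i)$ exactly when $e_i=1$. By (b), it does not enter at any site $j$ with $0<|j+n|\leq J$, for $x_i$ or for $x_*$. If we insert $\xi$ only at its sites other than $-n$, then $V_i'=O(\kappa^{n+J})$. If we insert it only at the site $-n$, in both sequences, then $V'_i=O(\kappa^N)$. Let $\mathcal L\xi$ be the derivative of $V(x_*)$ at $0$ when $\xi$ is inserted only at the site $-n$. Define $\mathcal L'\zeta$ likewise, using $U(x_*)$ and the site $n-1$. Then $\mathcal L,\mathcal L'=O(\kappa^n)$. Since $n+J\leq N$, at the origin we have
\begin{equation}\label{eq:first}
\partial_\xi V_i'=(e_i-e_*)\mathcal L+O(\kappa^{n+J}),\qquad
\partial_\zeta U_i'=(e_i'-e_*')\mathcal L'+O(\kappa^{n+J}),
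\end{equation}
where $e_*,e'_*$ are the corresponding indicators for $x_*$.

\smallskip\noindent\emph{The mixed derivative.}
Let $H$ be the bilinear form $\partial_U\partial_VG$ at $(U(x_*),V(x_*))$. Functions of $U$ alone or of $V$ alone cancel in \eqref{eq:Phi}. Hence, on $\mathbb B$,
\[
\Phi=\sum_iH(U_i',V_i'-V_{i+1}')+O(\kappa^{3(N-LK)}).
\]
Apply $\partial_\xi\partial_\zeta$ at the origin. By \eqref{eq:sizes}, every term is $O(\kappa^{2N-LK})$, except the one in which $\partial_\zeta$ falls on $U'$ and $\partial_\xi$ falls on $V'$. Since $2N-LK\geq2n+J$, \eqref{eq:first} gives
\begin{equation}\label{eq:mixed}
\partial_\xi\partial_\zeta\Phi(0)=\iota\,H(\mathcal L'\,\cdot\,,\mathcal L\,\cdot\,)+O(\kappa^{2n+J}).
\end{equation}

\smallskip\noindent\textbf{Claim.} \emph{There are real unit matrices $\xi_0,\zeta_0$ with $|H(\mathcal L'\zeta_0,\mathcal L\xi_0)|\geq C^{-1}e^{-2(\gamma+\delta')n}$.}

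\smallskip
Choose $r\in R'$ with $\lambda_r-\lambda_{r+1}=\gamma$, and let $r^-<r<r^+$ be its neighbors in $R\cup\{0,d\}$. A bounded variation of $M_{-n}$ moves the flag at time $-n+1$ in any prescribed unit direction. Choose a direction which moves $E^r$ and no other member of the flag. This property is preserved under iteration. At time $j$ such a variation $\dot V^r_j$ lies in $\operatorname{Hom}(E_j^r/E_j^{r^-},E_j^{r^+}/E_j^r)$. That space is $O(\delta)$-close to a coordinate block, on which the elements of $\mathcal D$ multiply norms by exactly $e^{-\gamma}$. So $\|\dot V^r_{n-1}\|\geq C^{-1}e^{-2(\gamma+\delta')n}$.

Let $H^r_j$ be the mixed Hessian of $\log\det(I-UV)$ at $(U^r_j,V^r_j)$. It is $O(\delta)$-close to $-\operatorname{tr}(\dot U\dot V)$, so it is uniformly non-degenerate. Take $\log\det$ in \eqref{eq:identity} and differentiate in $U_{j+1}$ and in $V_j$. This shows that $H^r_j(\dot U_j,\dot V_j)$ is constant for $-n<j<n$. A bounded variation of $M_{n-1}$ produces any prescribed unit vector $\dot U^r_{n-1}$. Choose it to pair maximally with $\dot V^r_{n-1}$. The other indices of $R'$ contribute nothing, because their $\dot V$ vanish. This proves the claim.

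\smallskip\noindent\emph{Conclusion.}
The error in \eqref{eq:mixed}, divided by the bound in the claim, is at most $Ce^{5\delta'N-\gamma J}$. By \eqref{eq:sizes}, the third derivatives of $\Phi$ near $0$ are $O(\kappa^{2n-2K})$. So the relative variation of the mixed derivative over $\|\xi\|,\|\zeta\|\leq\tau$ is at most $C\tau e^{2\gamma K+4\delta'N}$. Both quantities tend to $0$. Throughout that region, the mixed derivative in the directions $\xi_0,\zeta_0$ therefore has modulus at least $b:=C^{-1}e^{-2(\gamma+\delta')N}$.

Restrict $\Phi$ to a rectangle in these directions, with coordinates $s,t$ and sides at most $2\tau$. Let $a>0$. For $t\neq t'$, the set of $s$ with $|\Phi(s,t)|,|\Phi(s,t')|\leq a$ has measure at most $4a/(b|t-t'|)$. By the Cauchy--Schwarz inequality, the square of the area of $\{|\Phi|\leq a\}$ is at most
\[
2\tau\iint\min\Big\{2\tau,\frac{4a}{b|t-t'|}\Big\}\,dt\,dt'\leq C\tau^4\Big(\frac a{b\tau^2}\Big)^{1/2}.
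\]
Take $a=C\kappa^{2N+L^2K}$. By Fubini's theorem, the probability is at most
\[
C\Big(\frac a{b\tau^2}\Big)^{1/4}\leq CN\exp\Big(\frac{2\alpha LK-\rho L^2K+5\delta'N}4\Big)\leq Ce^{-\rho K}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
A cycle of size $N$ is determined by $K$ and by at most $\ell$ words of $Y$ of length at most $3N$. By the bound on $h_{\rm top}(Y)$, there are at most $Ce^{\rho\varepsilon N/2}$ such cycles. For each of them the probability in Proposition \ref{prop:prob} is at most $Ce^{-\rho\varepsilon N}$. By the Borel--Cantelli lemma, for almost every $\omega$ with $A_\omega\in\cU$, only finitely many cycles satisfy \eqref{eq:tie}. By Lemma \ref{lem:tie}, $\cE$ is null.
\end{proof}

\section{Criterion for locking}\label{sec:lock}

Let $\cO$ be a periodic orbit of period $\pi_0$. Let $Z_\cO$ be the set of $x$ such that $x[-\pi_0,\pi_0]$ is not a word of $\cO$. Every invariant measure other than $\cO$ gives positive mass to $Z_\cO$. We call $\cO$ \emph{non-resonant} for $A$ if the eigenvalues of its return matrix satisfy three conditions. They are simple; two of them have the same modulus only if they are complex conjugate; and the arguments in $(0,\pi)$ of the non-real ones, together with $\pi$, are rationally independent.

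\begin{proposition}\label{prop:lock}
Let $A\in\cC_\Theta$, and let $\cO$ be non-resonant. Suppose that, for some $\eta>0$,
\begin{equation}\label{eq:strict}
\ip c{\lambda(A,\nu)}+\eta\,\nu(Z_\cO)\leq\ip c{\lambda(A,\cO)}\qquad\text{for all invariant }\nu.
\end{equation}
Then $(A,c)$ is locked.
\end{proposition}

\begin{proof}
Let $\Omega$ be the set of points of $Z_\cO$ which return to $Z_\cO$ infinitely often in both directions. Let $t(x)$ be the return time and $\hat T$ the return map. With the words $x[-\pi_0,t(x)+\pi_0]$ as symbols, $(\Omega,\hat T)$ is a countable Markov shift. Between two visits to $Z_\cO$ an orbit follows $\cO$; we call this a \emph{stay}. For $B$ near $A$ and $c'\in\fa_\Theta$ near $c$, put $a_i=c_i-c_{i+1}$, $a_i'=c'_i-c'_{i+1}$ and
\[
B_i=e^{-(\lambda_1+\dots+\lambda_i)(B,\cO)}\wedge^iB,\qquad\hat B_i(x)=B_i^{t(x)}(x),\qquad
F_k(B,c',x)=\prod_{i=1}^d\|\hat B_i^k(x)\|^{a_i'}.
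\]

The products of $B_i$ along $\cO$ are bounded, uniformly in $B$. During a stay of length $t$, the $j$-th factor differs from the one on $\cO$ by $O(e^{-\alpha\min(j,t-j)})$. It follows that all products within a stay are uniformly bounded. Replacing the factors with $n\leq j<t-n$ by those on $\cO$ changes the product by $O(e^{-\alpha n})$. Likewise, $\hat B_i$ satisfies the regularity assumption of Lemma \ref{lem:closing}.

A weight $a_i'$ can be negative only for $i\in\Theta\cup\{d\}$. For these $i$, \eqref{eq:mult} and the preceding estimate bound the norms of products within a stay from below. Hence $\|\hat B_i^k\|\geq C^{-k}$ for these $i$. Also, $C_3F_k$ is submultiplicative for a uniform constant $C_3$.

Fix $o\in\cO$. The eigenvalues of modulus $1$ of $A_i^{\pi_0}(o)$ span a line or a plane. Let $P_i$ be the spectral projection onto it. On a plane the matrix acts as a rotation, for a suitable inner product. Let $\mathcal R$ be the set of tuples $(\pm R_iP_i)_i$, where $R_i$ is any rotation of the plane, or the identity of the line. Different planes correspond to different pairs of eigenvalues. By non-resonance, every element of $\mathcal R$ is, up to signs, a limit of tuples $(A_i^{l\pi_0}(o))_i$ with $l\to\infty$. Conversely, $(B_i^{l\pi_0}(o))_i$ is close to $\mathcal R$ when $l$ is large and $B$ is close to $A$.

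\medskip\noindent\textbf{Claim 1.} \emph{For each $k$, $\ \limsup_{(B,c')\to(A,c)}\sup_xF_k(B,c',x)\leq\sup_xF_k(A,c,x)$.}

\smallskip
Fix a large threshold, and let $B$ be close to $A$. Given $x$, modify its first $k$ stays as follows. Keep the stays shorter than the threshold. In each longer stay, insert periods in the middle, so that the middle factors for $A$ approximate the original middle factors for $B$, up to signs and for all $i$ at once. We obtain a point $x'$ such that each $\hat A^k_i(x')$ is as close as we wish to $\pm\hat B^k_i(x)$, uniformly in $x$. The claim follows.

\medskip\noindent\textbf{Claim 2.} \emph{$\chi:=\lim\frac1k\log\sup_xF_k(A,c,x)\leq-\eta$.}

\smallskip
We may assume that $\chi>-\infty$, and we ignore the indices with $a_i=0$. By \eqref{eq:strict},
\begin{equation}\label{eq:per}
\sum_ia_i\log\rad\hat A_i^k(z)\leq-\eta k\qquad\text{whenever }\hat T^kz=z .
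\end{equation}
Compactify the alphabet of $\Omega$ by one symbol $\infty$. To $x\in\Omega$ associate its sequence of symbols together with the sequence of tuples $(\hat A_i(\hat T^jx))_i$. The closure of the set of these sequences is a compact invariant set, and $F_k$ extends continuously to it. By (F1), it carries an ergodic measure $\nu$ whose top exponents $\chi_i$ satisfy $\sum a_i\chi_i=\chi$. They are all finite.

Suppose that the symbol $\infty$ has measure zero. Then $\nu$ is a measure on $\Omega$. Apply Lemma \ref{lem:closing}(ii) to $\wedge^{d_i}\hat A_i$, where $d_i$ is the multiplicity of $\chi_i$, and close one long recurrent segment of a typical orbit. We get periodic points with $\frac1k\log\rad\hat A_i^k\geq\chi_i-o(1)$ for all $i$. If $a_i<0$, then $d_i=1$ by domination, and equality holds up to $o(1)$. So \eqref{eq:per} gives $\chi\leq-\eta$.

Suppose now that $\infty$ has positive measure. By recurrence, it suffices to show that $F_k\leq Ce^{-\eta k}$, with $C$ independent of $k$, at each point whose symbols at $0$ and $k-1$ are $\infty$. Such a point is a limit of points $x\in\Omega$ in which these two stays become arbitrarily long. Cut both stays near their midpoints, at the phase of $o$. Then $\hat A_i^k(x)=J_iM_iJ_i'$, where $J_i,J_i'$ are products within stays. Along a subsequence, $M_i$ tends to a matrix $\bar M_i=P_i\bar M_iP_i$. By the bounds on $J_i,J_i'$, and by \eqref{eq:mult} when $a_i<0$, the limit of $F_k$ is at most $C\prod\|\bar M_i\|^{a_i}$.

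Close the word between the two cuts by inserting periods of $\cO$. We obtain $\hat T$-periodic points of period $k-1$ whose matrices tend to $\pm R_i\bar M_i$, with any prescribed rotations $R_i$. Choose $R_i$ so that $R_i\bar M_i$ is symmetric on the image of $P_i$. Then $\rad(R_i\bar M_i)$ is comparable to $\|\bar M_i\|$, and \eqref{eq:per} gives the required bound. This proves Claim 2.

\medskip
Choose $k$ with $C_3\sup F_k(A,c,\cdot)<e^{-\eta k/2}$. By Claim 1, the same holds for all $(B,c')$ near $(A,c)$. Submultiplicativity then gives
\[
\ip{c'}{\lambda(B,\nu)}+\tfrac\eta2\,\nu(Z_\cO)\leq\ip{c'}{\lambda(B,\cO)}
\]
for all ergodic $\nu$, and hence for all invariant $\nu$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{theorem}\label{thm:random}
Let $A\in\cC_\Theta$, and let $c\in\fa_\Theta$ satisfy $\sum c_i\neq0$. Then $(A_\omega,c)$ is almost surely locked.
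\end{theorem}

\begin{proof}
Fix a periodic orbit $\cO$, of period $\pi_0$. If $u$ is a long word of $\cO$, then $\xi_u$ enters exactly one factor of the return matrix. So this matrix has an absolutely continuous law, and $\cO$ is almost surely non-resonant.

Next fix all variables except the $s_u$ with $|u|=2\pi_0+1$. The set of real values of these variables for which $\cO$ is maximizing is convex, so its boundary is null. At an interior point, $\cO$ remains maximizing when $A_\omega$ is multiplied by $\exp(\eta1_{Z_\cO}/\sigma)$ with $\eta>0$ small. This is \eqref{eq:strict}. There are countably many periodic orbits, so Theorem \ref{thm:key} and Proposition \ref{prop:lock} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Being locked is an open condition. Density follows from Theorem \ref{thm:random}, since $\epsilon_0$ is arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
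Fix $\Theta$. For $A\in\cC_\Theta$, let $\mathfrak m(A)$ be the proportion of unit vectors $c\in\fa_\Theta$ for which $(A,c)$ is locked. The locked pairs form an open set, so $\mathfrak m$ is lower semicontinuous. By Theorem \ref{thm:random} and Fubini's theorem, $\mathfrak m(A_\omega)=1$ almost surely. Thus $\{\mathfrak m=1\}$ is a dense $G_\delta$ subset of $\cC_\Theta$. There are finitely many sets $\Theta$. So, for all $A$ in a residual subset of $\cC$, we have $\mathfrak m(A)=1$ with $\Theta=\Theta(A)$.

Take such an $A$. For $c\in\fa_\Theta$, the rearrangement inequality gives $\ip c{w\lambda(A,\mu)}\leq\ip c{\lambda(A,\mu)}$ for all $w\in W_\Theta$. So the support function of $\mathcal K(A)$ at $c$ is $\max_\mu\ip c{\lambda(A,\mu)}$. Suppose that $c$ is interior to $\fa_\Theta$ and that $(A,c)$ is locked, with orbit $\cO$. Then the support function equals $\ip\cdot{\lambda(A,\cO)}$ near $c$. Hence $\lambda(A,\cO)$ is a corner, and it is the only point of $\mathcal K(A)$ at which $\ip c\cdot$ is maximal. Any measure with this Lyapunov vector is maximizing, so it is $\cO$. Finally, $\mathcal K(A)$ is $W_\Theta$-invariant, and the cones $w\fa_\Theta$ cover $\R^d$.
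\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $A\in\mathcal V$ and take $\Theta=\emptyset$. By Theorem \ref{thm:random} and Fubini's theorem, after a small perturbation $(A,c(s))$ is locked for almost every $s\in(0,d)$. The function $f(s)=\frac1s\max_\mu\ip{c(s)}{\lambda(A,\mu)}$ is continuous and non-increasing, and $f(1)>0>f(d)$. Let $s_0$ be its largest zero, and put $j=\lfloor s_0\rfloor+1$. Choose $s\in(s_0,j)$, close to $s_0$, such that $f(s)>f(j)$ and $(A,c(s))$ is locked, with orbit $\cO$.

The cocycle $A'=e^{-f(s)}A$ is close to $A$. The pair $(A',c(s))$ is locked, and $\ip{c(s)}{\lambda(A',\cO)}=0$. Moreover $\lambda_j(A',\cO)<0$, since otherwise $f(j)\geq f(s)$. So, for every $B$ near $A'$, the Lyapunov dimension $s(B)$ of $\cO$ is close to $s$. By locking, every other measure $\nu$ has $\ip{c(s(B))}{\lambda(B,\nu)}<0$, and thus has smaller Lyapunov dimension.
\end{proof}

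\section{Further comments and questions}\label{sec:questions}

\subsection{The rest of the spectrum}
Theorem \ref{thm:A} describes the boundary of a convex hull in almost every direction. It does not describe the exceptional directions, where aperiodic measures should occur, as they do for the fish. Nor does it show that the Lyapunov spectrum is itself convex, or determine which walls $\lambda_i=\lambda_{i+1}$ it meets.

\subsection{Weights with zero sum}
Scalar perturbations are essential in Lemma \ref{lem:stable} and in Theorem \ref{thm:random}. They have no effect when $\sum c_i=0$, and they are not available in $\mathrm{SL}(d,\R)$.

\begin{question}
Is $\lambda_1-\lambda_d$ typically maximized by a periodic orbit? Does Theorem \ref{thm:A} hold for $\mathrm{SL}(d,\R)$ cocycles?
\end{question}

\subsection{Locally constant cocycles}
The series in \eqref{eq:random} converge in the H\"older norm. So every locally constant cocycle in $\cC_\Theta$ is a H\"older limit of locally constant cocycles that are locked for a prescribed $c$ as in Theorem \ref{thm:B}. The approximating cocycles may depend on many coordinates.

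\begin{question}
Does Theorem \ref{thm:A} hold for almost every cocycle that depends only on the zeroth coordinate?
\end{question}

\appendix
\section{Proof of Lemma \ref{lem:closing}}

The Oseledets theorem, which holds for non-invertible matrices over an invertible base \cite{FLQ,DF}, gives an equivariant splitting $E\oplus F$ with tempered projections. Let $\varkappa>0$ be smaller than the gap between the first two exponents. Define an inner product at $x$ for which $E\perp F$, which is Euclidean on $E$, and for which
\[
\|v\|_x^2=\sum_{n\geq0}e^{2\varkappa n-2S_ng(x)}\|B^n(x)v\|^2\qquad(v\in F(x)).
\]
In these norms, $e^{-g}B$ has the form $\pm1\oplus Q$ with $\|Q\|\leq e^{-\varkappa}$. The distortion of the norms is tempered. So is $e^{-g}$, because $g$ is integrable. By the theorems of Lusin and Egorov, there is a compact set $\Lambda$, of measure as close to $1$ as we wish, such that the splitting and the norms are continuous on $\Lambda$, and such that for $x\in\Lambda$:
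\begin{itemize}
\item the distortion and $e^{-g}$ at $T^jx$ are at most $Ce^{\alpha|j|/10}$, for all $j\in\Z$;
\item $B^n(x)$ and $B^n(T^{-n}x)$ have norms at least $e^{-Cn}$, for $n\geq1$. After division by their norms, they are within $Ce^{-\varkappa n}$ of rank one maps, the first with kernel $F(x)$ and the second with image $E(x)$.
\end{itemize}
If $x,y\in\Lambda$ agree on $[-N,N]$, these products at $x$ and at $y$ differ by at most $e^{Cn-\alpha N}$. Take $n$ to be a small multiple of $N$. Then the splittings at $x$ and $y$ are $O(e^{-2\theta N})$-close, for some $\theta\in(0,\alpha/2)$. This is Brin's argument; see \cite{DF}.

Let $x,T^nx\in\Lambda$, and let $z$ agree with $x$ on $[-N,n+N]$. In the norms along the orbit of $x$, the matrices $e^{-g(T^jx)}B(T^jz)$ and $e^{-g(T^jx)}B(T^jx)$ differ by at most $Ce^{-\alpha N-\alpha\min(j,n-j)/2}$. The latter have norm $1$. Hence
\[
e^{-S_ng(x)}B^n(z)=(\pm1\oplus Q)+O(e^{-\alpha N}),\qquad\|Q\|\leq e^{-\varkappa}.
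\]
At a junction of the chain, the change of splitting and norm has the form $(\pm1\oplus Q')+O(e^{-2\theta N})$. For large $N$ we have $\|Q'\|\leq e^{\varkappa/2}$, by uniform continuity.

Thus, for the concatenation $z$, the matrix $e^{-S}B^n(z)$ is a product of $k$ matrices $(\pm1\oplus Q_i)+O(e^{-2\theta N})$ with $\|Q_i\|\leq e^{-\varkappa/2}$. Each of them preserves the cone $\|v_F\|\leq\|v_E\|$, and on this cone it multiplies $\|v_E\|$ by $1+O(e^{-2\theta N})$. This proves (i). If the chain is periodic, the spectral radius is the growth rate of the vectors in the cone, because the cone has non-empty interior. This proves (ii). \qed

\end{document}
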